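# Global exact controllability of the Schrödinger equation by deformations of the domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a quantum particle in any smooth bounded connected domain of $\mathbb R^d$, $d\ge2$. We prove that it can be steered exactly from any smooth state to any other of the same norm, in any prescribed time, by a smooth motion of the walls that returns to the initial shape. One motion can do this simultaneously for any finite orthonormal family of states. In large time, it suffices to use arbitrarily small vibrations of a part of the boundary that satisfies the geometric control condition.

## 1. Introduction

We study the equation
$$
i\partial_tu=-\Delta u\ \text{ in }\Omega(t),\qquad u=0\ \text{ on }\partial\Omega(t), \tag{1}
$$
in which the control is the domain $\Omega(t)$. The problem goes back to Rouchon [26].

### Previous results

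- In dimension one, Beauchard [4] proved exact controllability in large time between neighbourhoods of eigenstates. See [5] for a local result for a nonlinear equation, and [2] for global approximate controllability.
- For radial states in a disc of variable radius, Moyano [19] proved local exact controllability near certain trajectories.
- For general domains in dimension $d\geq2$, Duca, Joly and Turaev [11] proved approximate controllability of one state, in $L^2$ and in large time. They point out that the exact results are local and essentially one-dimensional, while their global result is not exact.

To my knowledge, no exact controllability result for (1), even a local one, was known in dimension $d\ge 2$ without radial symmetry.

For the related problem of control by a potential, global exact controllability is known in dimension one. It holds simultaneously for finitely many states in large time [18], and in small time on the circle [20]; see also [7]. In higher dimension there are local results [24] and results in infinite time [21].

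### New results

Let $\Omega\subset\mathbb R^d$, $d\geq 2$, be open, bounded and connected, with $C^\infty$ boundary. Let $A=-\Delta$ be the Dirichlet Laplacian. For integers $s\geq 1$ put $X^s=D(A^s)\subset H^{2s}(\Omega)$ and $\|u\|_s=\|A^su\|$, where $\|\cdot\|$ is the $L^2$ norm. The space of *smooth states* is
$$
X^\infty=\bigcap_s X^s=\{u\in C^\infty(\overline\Omega):\ \Delta^mu|_{\partial\Omega}=0\text{ for all }m\ge0\}.
$$
An *$N$-frame* is an $L^2$-orthonormal $N$-tuple. Operators act on tuples componentwise.

A *$C^k$ loop* on $[0,T]$, with $4\le k\le\infty$, is a $C^k$ map $h:\mathbb R\times\mathbb R^d\to\mathbb R^d$ such that each $h_t$ is a diffeomorphism and $h_t=\mathrm{id}$ for $t\notin(0,T)$. Equation (1) on $\Omega(t)=h_t(\Omega)$ defines a unitary operator $U_h:u(0)\mapsto u(T)$ on $L^2(\Omega)$.

**Theorem A (arbitrary time).** *Let $T>0$ and $N\geq1$. For any two $N$-frames $u^0,u^1$ in $X^\infty$ there is a $C^\infty$ loop $h$ on $[0,T]$ such that*
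$$U_hu^0=u^1 .$$
*For each finite $k\ge4$ there is $s=s(\Omega,N,k)$ such that the same holds for frames in $X^s$, with a $C^k$ loop.*

Smooth loops preserve $X^\infty$ (Lemma 1) and inner products. So Theorem A determines the reachable set of every finite family of smooth states: these are the only constraints. For example, the ground state can be turned exactly into any excited state, and every unitary gate on finitely many eigenstates can be realized exactly, in any time.

Now let $\Gamma\subset\partial\Omega$ be relatively open. A *$\Gamma$-loop* is a loop that fixes $\partial\Omega\setminus\Gamma$ pointwise. Write $|\cdot|_k$ for the $C^k$ norm in $(t,x)$. Write $E(I)$ for the span of the eigenfunctions of $A$ with eigenvalue in $I$. We use the following condition.

> **(H)** There are a compact set $\Gamma_0\subset\Gamma$ and constants $M>0$, $\delta\in(0,\frac12]$ such that, for all large $\lambda$,
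> $$\|z\|\le\lambda^M\|\partial_\nu z\|_{L^2(\Gamma_0)}\qquad\text{for all } z\in E([\lambda-\lambda^\delta,\lambda+\lambda^\delta]).$$

Condition (H) always holds for $\Gamma=\partial\Omega$. It also holds if the wave equation is observable from a compact subset of $\Gamma$, as it is under the geometric control condition of Bardos, Lebeau and Rauch [3]. Both facts are checked in §7.

**Theorem B (small localized vibrations).** *Assume (H). Given $N\ge1$ and a finite $k\geq4$, there is $s$ with the following property. For all $R,\varepsilon>0$ there is $T_0$ such that, for every $T\geq T_0$ and all $N$-frames with $\|u^0\|_s,\|u^1\|_s\le R$, some $C^k$ $\Gamma$-loop $h$ on $[0,T]$ satisfies*
$$U_hu^0=u^1,\qquad |h-\mathrm{id}|_k\le\varepsilon .$$
*If the frames lie in $X^\infty$, the loop can be taken $C^\infty$.*

In §8 we show that small time and small amplitude cannot be had together, and that Theorem B is false for general $\Gamma$. Approximate controllability, in contrast, holds for every nonempty $\Gamma$ (Proposition 5).

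Unlike [11], we assume a smooth boundary, and our vibrations are resonant rather than adiabatic. We do not try to optimize $s$.

### Method

Moving the boundary changes the principal part of the operator, so the end-point map loses derivatives. The proof has two main ideas.

1. We steer all data to one special tuple $\phi$, whose free evolutions have normal derivatives $(-it)^j/j!$ up to $O(|t|^\infty)$. Near $t=0$, linearized simultaneous control at high frequency then becomes a Hermite interpolation problem with polynomial cost.
2. We apply infinitely many pulses, of increasing frequency, on time intervals accumulating at $t=0$. A short pulse cannot repair low frequencies, so its low-frequency errors must be anticipated by earlier controls. A single Schauder fixed point, of Lyapunov–Perron type, does this for all pulses at once.

We never have to invert the linearized equation on a moving domain.

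Several tools come from earlier work. Iteration on shrinking time intervals appears in [14, 16]; see the survey [17]. Our frequency scales are those of Nash–Moser schemes. Combining uniform approximate controllability with a topological argument follows [1]. We also use resonant averaging as in [9], the genericity methods of [23, 27], frequency-domain observability as in [8, 25], and time contraction by dilations as in [6].

## 2. The propagator

Inner products are linear in the first argument. Let $(\varphi_l)$ be a real orthonormal eigenbasis of $A$, with eigenvalues $\lambda_1\le\lambda_2\le\dots$. We use two standard facts.

- *Time reversal.* If $u(t)$ solves (1) on $\Omega(t)$, then $\overline{u(-t)}$ solves it on $\Omega(-t)$.
- *Unique continuation.* The normal derivative of a Dirichlet eigenfunction cannot vanish on a nonempty open subset of the boundary. Hence neither can a product of two such derivatives.

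For a real vector field $\xi$ put $D_\xi=\xi\cdot\nabla+\frac12\operatorname{div}\xi$. Let $\mathsf J=\partial_xh$ and $J=\det \mathsf J$. As in [10], the unitary substitution $v=J^{1/2}u\circ h$ turns (1) into $i\partial_tv=H(t)v$ on $\Omega$, where
$$
H(t)v=-J^{-1/2}\operatorname{div}\big(J\,\mathsf J^{-1}\mathsf J^{-\top}\nabla(J^{-1/2}v)\big)+iD_{\mathsf J^{-1}\partial_th}\,v .
$$
This operator is self-adjoint with domain $X^1$. Its coefficients are analytic functions of the derivatives of $h$ of order at most three. Norms of such operators are taken in $\mathcal L(X^1,L^2)$.

We use Kato's theorem [22, Ch. 5]. Suppose that $H(t)$ is self-adjoint with domain $X^1$ and is $C^1$ in $t$, that $f\in C^1(L^2)$, and that the initial value is in $X^1$. Then the unique weak solution of $i\partial_tv=Hv+f$ lies in $C^1(L^2)\cap C(X^1)$. This remains true if a $C^1$ family of bounded operators is added to $H$.

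**Lemma 1.** *Let $H\in C^\infty([t_0,t_1];\mathcal L(X^1,L^2))$ be self-adjoint with domain $X^1$, with all time derivatives vanishing at $t_0$ and $t_1$. Let $s\geq1$ and $\Lambda\geq1$. Assume*
$$
\|v\|_1\le C_0(\|H(t)v\|+\|v\|),\qquad \|\partial_t^lH(t)\|\le\Lambda^{l-1}\beta(t)\quad(1\le l\le s),
$$
*where $\sup\beta+\int\beta\le C_0$. Then the propagator maps $D(H(t_0)^s)$ to $D(H(t_1)^s)$, and*
$$
\|H(t_1)^sv(t_1)\|\le C(s,C_0)\big(\|H(t_0)^sv(t_0)\|+\Lambda^s\|v(t_0)\|\big).
$$
*For $s=1$ the right side also bounds $\sup_t\|v(t)\|_1$. The same statements hold backward in time.*

*Proof.* Put $v_j=(i\partial_t)^jv$ and $H_l=(i\partial_t)^lH$. Differentiating the equation gives
$$
(i\partial_t-H)v_j=v_{j+1}-Hv_j=\sum_{l=1}^j\binom jlH_lv_{j-l}. \tag{2}
$$
At the endpoints, $v_j=H^jv$.

To justify this, suppose $v\in C^j(L^2)\cap C^{j-1}(X^1)$ with $1\le j<s$. Then $v_j$ solves the differential equation in (2) weakly. By (2) at level $j-1$, we have $v_{j-1}-(H+i)^{-1}v_j\in C^1(X^1)$. So the right side of (2) is $jH_1(H+i)^{-1}v_j$ plus an element of $C^1(L^2)$. Kato's theorem gives $v_j\in C^1(L^2)\cap C(X^1)$. By induction, $v\in C^s(L^2)\cap C^{s-1}(X^1)$.

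Let $\mathcal E=\sum_{j=0}^s\Lambda^{-j}\|v_j\|$. The elliptic estimate and (2) give, by induction, $\|v_j\|_1\le C\Lambda^{j+1}\mathcal E$ for $j<s$. Hence for $j\le s$ the right side of (2) has norm at most $C\beta\Lambda^j\mathcal E$. By Duhamel's formula and unitarity,
$$\mathcal E(t)\le \mathcal E(t_0)+C\int_{t_0}^t\beta\,\mathcal E.$$
Gronwall's lemma finishes the proof. ∎

Now let $h=\mathrm{id}+\xi$, with $\xi$ smooth and $|\xi|_3$ small. Then
$$
H=A+H^{\rm lin}[\xi]+O(|\xi|_3^2),\qquad H^{\rm lin}[\xi]=[\Delta,D_\xi]+iD_{\partial_t\xi}.
$$
For smooth solutions $f,z$ of the free equation $i\partial_tv=Av$, Green's formula gives
$$
\langle H^{\rm lin}[\xi]f,z\rangle=i\frac d{dt}\langle D_\xi f,z\rangle-\int_{\partial\Omega}(\xi\cdot\nu)\,\partial_\nu f\,\overline{\partial_\nu z}. \tag{3}
$$
If $\xi$ vanishes for $t\notin[t_0,t_1]$, let $U(t_1,t_0)$ be the propagator and set
$$
V[\xi]=e^{it_1A}U(t_1,t_0)e^{-it_0A},\qquad L[\xi]=-i\int e^{itA}H^{\rm lin}[\xi]e^{-itA}\,dt .
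$$
Thus $V[\xi]$ is the effect of the deformation on $e^{itA}v(t)$. By Duhamel's formula, it is strongly continuous on $L^2$ as a function of $\xi$ in the norm $|\cdot|_3$, for fixed $t_0,t_1$. By (3), for $\phi\in X^\infty$,
$$
\langle L[\xi]\phi,\varphi_l\rangle=i\iint_{\mathbb R\times\partial\Omega}(\xi\cdot\nu)\,\partial_\nu(e^{-itA}\phi)\,e^{i\lambda_lt}\,\partial_\nu\varphi_l. \tag{4}
$$

**Lemma 2.** *If $t_1-t_0\le1$, then*
$$
\|V[\xi]\phi-\phi\|\le C|\xi|_3\|\phi\|_1,\qquad \|V[\xi]\phi-\phi-L[\xi]\phi\|\le C|\xi|_4^2\|\phi\|_2 .
$$

*Proof.* Let $f=e^{-itA}\phi$, and let $v$ be the solution with $v(t_0)=f(t_0)$. The first bound follows from $(i\partial_t-H)(v-f)=(H-A)f$.

Let $f_1$ solve $(i\partial_t-A)f_1=H^{\rm lin}[\xi]f$ with $f_1(t_0)=0$. The source is $O(|\xi|_4\|\phi\|_2)$ in $C^1(L^2)$. So $\|\partial_tf_1\|$, and therefore $\|f_1\|_1$, obeys the same bound. The second estimate follows from
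$$
(i\partial_t-H)(v-f-f_1)=(H-A-H^{\rm lin}[\xi])f+(H-A)f_1.\qquad∎
$$

## 3. Nonresonant shapes

In §§3–4, $\Gamma$ is any nonempty open subset of $\partial\Omega$. Fix an open ball $B$ centred on $\Gamma$ with $B\cap\partial\Omega\subset\Gamma$, and put $O=\Omega\cup B$.

Let $\mathcal V$ be the Fréchet space of smooth time-independent vector fields on $\mathbb R^d$ that vanish outside $O$. Let $\mathcal D$ be the connected component of $0$ in the open set of those $\xi\in\mathcal V$ for which $\mathrm{id}+\xi$ is a diffeomorphism. These diffeomorphisms preserve $O$ and fix $\partial\Omega\setminus\Gamma$. The Dirichlet eigenvalues $\lambda_j(\xi)$ of $\Omega_\xi=(\mathrm{id}+\xi)(\Omega)$ are continuous on $\mathcal D$.

The next lemma is a localized version of a result of Privat and Sigalotti [23].

**Lemma 3.** *For a dense set of $\xi\in\mathcal D$, the numbers $\lambda_j(\xi)$, $j\geq 1$, are linearly independent over $\mathbb Q$.*

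*Proof.* By Baire's theorem it suffices to show that, for $c\in\mathbb R^K\setminus\{0\}$, the function $\Phi=\sum_{j\le K}c_j\lambda_j$ vanishes on no nonempty open subset of $\mathcal D$.

*Step 1: $\Phi\not\equiv0$.* Let $\omega\Subset\Omega$ be a union of $K$ open balls with disjoint closures and distinct, nearly equal radii. Its first $K$ eigenvalues $\mu_j$ are the ground energies of the balls. So we can arrange that $\sum c_j\mu_j\ne0$.

The set $O'=O\setminus\overline\omega$ is connected, since $d\geq2$. Choose a finite union $Z\subset O'$ of disjoint closed balls with $|O'\setminus Z|<1/n$. By shrinking these balls and moving their centres, we get a diffeomorphism $g$ with $g(Z)\subset B\setminus\overline\Omega$, joined to the identity by an isotopy compactly supported in $O'$.

The domain $\Omega_n=g^{-1}(\Omega)$ is of the form $\Omega_\xi$ with $\xi\in\mathcal D$. It contains $\omega$, and $|\Omega_n\setminus\omega|<1/n$. In particular $\lambda_j(\Omega_n)\le\mu_j$. Extend the first $K$ eigenfunctions of $\Omega_n$ by zero. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to an orthonormal family. This family vanishes outside $\omega$, so it lies in $H^1_0(\omega)$. By min–max, $\lambda_j(\Omega_n)\to\mu_j$. Hence $\Phi(\xi_1)\ne0$ for some $\xi_1\in\mathcal D$.

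*Step 2: analytic continuation.* Suppose that $\Phi=0$ near some $\xi_0$. Join $\xi_0$ to $\xi_1$ by a polygonal path in $\mathcal D$.

Let $\psi_1,\psi_2$ be real orthonormal eigenfunctions of $\Omega_\xi$ with a common eigenvalue at most $\lambda_K(\xi)$. Consider the linear forms on $\mathcal V$
$$
I_{pq}(\eta)=-\int_{\partial\Omega_\xi}\big(\eta\circ(\mathrm{id}+\xi)^{-1}\cdot\nu\big)\,\partial_\nu\psi_p\,\partial_\nu\psi_q .
$$
After rotating the pair $(\psi_1,\psi_2)$, any nontrivial combination of $I_{11}-I_{22}$ and $I_{12}$ becomes a nonzero multiple of $I_{12}$. So these two forms are independent, by unique continuation.

As $\xi$ ranges over a compact set, the pairs $(\psi_1,\psi_2)$, pulled back to $\Omega$, form a compact subset of $(H^2)^2$. Independence is an open condition. Hence there are a finite-dimensional subspace $W\subset\mathcal V$ containing the path, and a connected open neighbourhood $\mathcal O$ of the path in $W\cap\mathcal D$, such that the two forms are independent on $W$ for all such pairs and all $\xi\in\mathcal O$.

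Let $\Sigma\subset \mathcal O$ be the closed set where one of $\lambda_1,\dots,\lambda_K$ is multiple. It is the countable union, over $j\le K$ and $m\geq2$, of the sets
$$
\Sigma_{j,m}=\{\lambda_{j-1}<\lambda_j=\dots=\lambda_{j+m-1}<\lambda_{j+m}\},\qquad\lambda_0:=0.
$$
Near a point of $\Sigma_{j,m}$, analytic perturbation theory [13] represents these $m$ eigenvalues as those of a real-analytic symmetric matrix $(\mathsf M_{pq})$. At that point $d\mathsf M_{pq}=I_{pq}$, by Hadamard's formula [12], which is the static case of (3). So $\Sigma_{j,m}$ lies locally in the codimension-two submanifold $\{\mathsf M_{11}=\mathsf M_{22},\ \mathsf M_{12}=0\}$.

It follows that $\mathcal O\setminus\Sigma$ is open, dense and connected. On this set $\Phi$ is analytic, and it vanishes on a nonempty open subset. Thus $\Phi=0$ on $\mathcal O$, which contradicts $\Phi(\xi_1)\neq0$. ∎

## 4. Approximate controllability with parameters

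Assume for the moment that the eigenvalues of $\Omega$ are rationally independent. By unique continuation, there are real fields $\eta_{jl}=\eta_{lj}\in C_c^\infty(B)$ with
$$\int_{\partial\Omega}(\eta_{jl}\cdot\nu)\,\partial_\nu\varphi_j\,\partial_\nu\varphi_l=1.$$
Let $SU(K)$ act on the span of $\varphi_1,\dots,\varphi_K$, and as the identity on its orthogonal complement.

**Lemma 4.** *Under this assumption, let $Y_1(p),\dots,Y_n(p)$ be skew-Hermitian $K\times K$ matrices with zero diagonal, depending continuously on $p$ in a compact metric space. Put $G(p)=e^{Y_n(p)}\cdots e^{Y_1(p)}$. There are fields $\xi^\epsilon_p\in C_c^\infty((0,1/\epsilon)\times B)$, continuous in $p$, with $|\xi_p^\epsilon|_k\le C_k\epsilon$ for all $k$, such that the following holds. For each $s$, the operators $V[\xi_p^\epsilon]$ are uniformly bounded on $X^s$ for small $\epsilon$, and*
$$
\lim_{\epsilon\to0}\ \sup_p\|V[\xi^\epsilon_p]u-G(p)u\|_s=0\qquad\text{for all }u\in X^s.
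$$

*Proof.* Take real $\chi_1,\dots,\chi_n\in C_c^\infty(0,1)$ of integral one, with successive disjoint supports. Put $Y(p,\tau)=\sum_m\chi_m(\tau)Y_m(p)$ and
$$
\zeta_{p,\tau}(t,x)=-i\sum_{j\ne l}Y_{jl}(p,\tau)e^{-i(\lambda_j-\lambda_l)t}\eta_{jl}(x),\qquad \xi_p^\epsilon(t,x)=\epsilon\,\zeta_{p,\epsilon t}(t,x).
$$
These fields are real because $Y$ is skew-Hermitian. Lemma 1, with $\Lambda=1$ and $\beta=C\epsilon$, gives the uniform bounds. By density and interpolation, it remains to prove convergence in $L^2$ for $u\in X^\infty$, along sequences $\epsilon\to0$, $p_\epsilon\to p$.

Let $v$ be the solution with $v(0)=u$, and set $c_\epsilon(\tau)=e^{itA}v(t)$ at $t=\tau/\epsilon$. By Lemma 1, $c_\epsilon$ is bounded in $X^1$. In $L^2$ we have, uniformly in $\tau$,
$$
\partial_\tau c_\epsilon=\mathcal B(\tau,\tau/\epsilon)c_\epsilon+o(1),\qquad \mathcal B(\tau,t)=-ie^{itA}H^{\rm lin}[\zeta_{p,\tau}](t)\,e^{-itA}.
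$$
So $c_\epsilon$ is uniformly Lipschitz in $L^2$, and a subsequence converges in $C([0,1];H^1_0)$ to some $c$.

Each matrix element $\langle\mathcal B\varphi_l,\varphi_j\rangle$ is a trigonometric polynomial in $t$. The differences $\lambda_j-\lambda_l$, $j\ne l$, are nonzero and pairwise distinct. Hence, by (3), its mean is $Y_{jl}(p,\tau)$ if $j,l\le K$, and $0$ otherwise.

One integration by parts gives $|\langle\mathcal Bf,\varphi_j\rangle|\le C_j\|f\|_{H^1}$. In the integrated equation for $\langle c_\epsilon,\varphi_j\rangle$, we may therefore replace $c_\epsilon$ by a finite spectral truncation of $c$, with arbitrarily small error. The Riemann–Lebesgue lemma then gives $\partial_\tau c=Y(p,\tau)c$. Thus $c(1)=G(p)u$. ∎

We now drop the assumption on the spectrum.

**Proposition 5.** *Let $\mathcal U$ be a compact set of $N$-frames in $X^s$. Let $\psi(p)$ be an $N$-frame depending continuously in $X^s$ on $p$ in a closed finite-dimensional ball. Let $k\ge4$ and $\varepsilon,\eta>0$. There is $T_0$ such that, for all $T\geq T_0$ and $u\in\mathcal U$, there are smooth $\Gamma$-loops $h^p$ on $[0,T]$ with*
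$$
|h^p-\mathrm{id}|_k\le\varepsilon,\qquad\|U_{h^p}u-\psi(p)\|_s\le\eta,
$$
*for which $p\mapsto U_{h^p}u$ is continuous in $L^2$.*

*Proof.* Use the first and last unit of time to move to and from a domain $\Omega_\xi$ given by Lemma 3, with $\xi$ small in $C^k$. The two propagators are fixed unitary maps. By Lemma 1 they are isomorphisms between the spaces $X^s$ of the two domains. So we may assume that the spectrum of $\Omega$ is rationally independent, provided we use only deformations supported in $B$.

Fix $u\in\mathcal U$. For large $K$, project $u$ and $\psi(p)$ on the first $K$ modes and orthonormalize. This gives frames $u^K$ and $\psi^K(p)$. For $K>N$, the map $G\mapsto Gu^K$ is a fibre bundle from $SU(K)$ onto the manifold of $N$-frames in $\mathbb C^K$. The ball is contractible, so there is a continuous $G(p)\in SU(K)$ with $G(p)u^K=\psi^K(p)$.

View tuples as rows, so that $N\times N$ matrices act on the right. Write $u=u^KS_K+u^{>K}$, where $S_K\to I$ and the high-mode part $u^{>K}$ tends to $0$ in $X^s$. Then
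$$
G(p)u=\psi^K(p)S_K+u^{>K}\longrightarrow\psi(p)\quad\text{in }X^s,\text{ uniformly in }p.
$$

Fix a large $K$. By subdividing a contraction of the ball, write $G(p)$ as a finite product of exponentials of continuous $\mathfrak{su}(K)$-valued maps. The skew-Hermitian matrices with zero diagonal, together with their commutators, span $\mathfrak{su}(K)$. By the Trotter and commutator product formulas, $G$ is a uniform limit of products of the type in Lemma 4.

We thus obtain a continuous family $\xi_p$ with $|\xi_p|_k\le\varepsilon$ and $\sup_p\|V[\xi_p]u-\psi(p)\|_s<\eta/2$. Since the $V[\xi_p]$ are uniformly bounded on $X^s$, the same family works for all frames near $u$.

Finally, the maps $p\mapsto e^{iTA}\psi(p)$, $T\in\mathbb R$, form a totally bounded set for the norm $\sup_p\|\cdot\|_s$. Choose a finite $\eta/2$-net in this set. Apply the construction to each member of the net, and cover $\mathcal U$ by finitely many of the resulting neighbourhoods. Let $T_0$ exceed the durations of these finitely many families. For $T\geq T_0$ the propagator on $[0,T]$ is $e^{-iTA}V[\xi_p]$, so one of the families has the required property. ∎

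## 5. High-frequency pulses

From now on assume (H). Choose real functions $\phi_0,\dots,\phi_{N-1}\in C^\infty(\overline\Omega)$ such that
$$
\Delta^m\phi_j=0,\qquad\partial_\nu(-\Delta)^m\phi_j=\delta_{mj}\qquad\text{on }\partial\Omega,\text{ for all }m\geq0.
$$
These conditions determine the normal derivatives of $\phi_j$ recursively, so such functions exist by Borel's lemma. They lie in $X^\infty$ and are linearly independent. Put $\phi=(\phi_0,\dots,\phi_{N-1})$. By Taylor's formula,
$$
\partial_\nu e^{-itA}\phi_j=m_j(t)+O(|t|^\infty),\qquad m_j(t)=\frac{(-it)^j}{j!}, \tag{5}
$$
uniformly on $\partial\Omega$ and with all time derivatives.

**Lemma 6.** *There is $a\ge0$ with the following property. For large $\Lambda$ put $\Lambda'=\Lambda^{3/2}$ and $\ell=\Lambda^{-\delta/2}$. There is a real-linear map $\mathcal R$ from $E((\Lambda,\Lambda'])^N$ to real vector fields in $C_c^\infty((-2\ell,-\ell)\times\mathbb R^d)$ that vanish on $\partial\Omega\setminus\Gamma$, such that for all integers $q\ge0$,*
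$$
|\mathcal Ry|_q\le C_q\Lambda^a(\Lambda')^{q}\|y\|,\qquad\|L[\mathcal Ry]\phi-y\|\le C_q\Lambda^{-q}\|y\| .
$$
*The constants $C_q$ do not depend on $\Lambda$.*

*Proof.* Fix real $\chi_0,\chi_1\in C_c^\infty(-2,-1)$ with $\chi_0\not\equiv0$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$. Put $\chi(t)=\chi_0(t/\ell)$ and $\widetilde E=E([\Lambda/4,4\Lambda'])$. We write $\widehat F(\tau)=\int e^{i\tau t}F(t)\,dt$.

*Step 1: observability.* For $z\in\widetilde E^N$ let
$$
\pi_z(t)=\chi(t)\sum_j\overline{m_j(t)}\,z_j,\qquad F_z(t)=e^{-itA}\pi_z(t).
$$
Norms of functions of $t$ or $\tau$ in this step are taken in $L^2(\mathbb R;L^2(\Omega))$. Rescale time, and use the equivalence of norms on polynomials of degree less than $N$ in each coordinate of $\widetilde E$. This gives
$$
\|F_z\|^2\geq c\,\ell^{2N-1}\|z\|^2,\qquad\|\partial_t^q\pi_z\|\le C_q\ell^{-q}\|F_z\|.
$$
Since $(i\partial_t-A)^qF_z=e^{-itA}(i\partial_t)^q\pi_z$, we get
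$$\|(\tau-A)^q\widehat F_z\|\le C_q\ell^{-q}\|\widehat F_z\|.$$

Let $r=(\Lambda/8)^\delta$, and let $\mathsf P_\tau$ be the spectral projector of $A$ on $[\tau-r,\tau+r]$. Since $r\ell=c\Lambda^{\delta/2}$,
$$
\|(1-\mathsf P_\tau)\widehat F_z\|=O(\Lambda^{-\infty})\|\widehat F_z\| .
$$
The normal derivative of this remainder obeys the same bound in $L^2(\mathbb R\times\partial\Omega)$, because $\partial_\nu$ has norm $O(\Lambda')$ on $\widetilde E$.

The term $\mathsf P_\tau\widehat F_z(\tau)$ vanishes unless $\Lambda/8\le\tau\le8\Lambda'$, and in that range (H) applies to it. Hence
$$
\|F_z\|\le(8\Lambda')^M\|\partial_\nu F_z\|_{L^2(\mathbb R\times\Gamma_0)}+O(\Lambda^{-\infty})\|F_z\|.
$$
For some fixed $a_0$ and all large $\Lambda$, it follows that
$$
\|z\|\le\Lambda^{a_0}\|\partial_\nu F_z\|_{L^2(\mathbb R\times\Gamma_0)}. \tag{6}
$$

*Step 2: a complex control.* Fix $\gamma\in C_c^\infty(\Gamma)$ with $\gamma\geq0$ and $\gamma=1$ on $\Gamma_0$. By (6), there is a unique $z\in\widetilde E^N$ such that
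$$
i\iint\gamma\,\partial_\nu F_z\,\overline{\partial_\nu F_{z'}}=\sum_j\langle y_j,z'_j\rangle\qquad\text{for all }z'\in\widetilde E^N .
$$
It is linear in $y$, and $\|z\|\le\Lambda^{2a_0}\|y\|$. The function $g=\chi\gamma\,\partial_\nu F_z$ satisfies
$$
i\iint g\,m_j(t)\,e^{i\lambda_lt}\,\partial_\nu\varphi_l=\langle y_j,\varphi_l\rangle\qquad(0\le j<N) \tag{7}
$$
whenever $\varphi_l\in\widetilde E$. By elliptic regularity and Sobolev embedding, there is a fixed $a_1$ such that
$$
\sup_t\|g(t)\|_{C^q(\partial\Omega)}\le C_q\Lambda^{a_1}(\Lambda')^q\|y\|. \tag{8}
$$

*Step 3: a real control for all modes.* Put $G_l(\tau)=\int_{\partial\Omega}\widehat g(\tau)\,\partial_\nu\varphi_l$. The left side of (7) equals $i(-1)^jG_l^{(j)}(\lambda_l)/j!$.

Choose $\theta\in C_c^\infty(\Lambda/2,2\Lambda')$, equal to $1$ near $[\Lambda,\Lambda']$, with $|\theta^{(q)}|\le C_q\Lambda^{-q}$. Define $g_1$ by $\widehat g_1=\theta\widehat g$. Then $g_1$ satisfies (7) for every $l$:

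- If $\lambda_l\in(\Lambda,\Lambda']$, then $\theta=1$ near $\lambda_l$.
- For the other $\varphi_l\in\widetilde E$, the right sides are zero. So $G_l$ vanishes to order $N$ at $\lambda_l$, and so does $\theta G_l$.
- If $\varphi_l\notin\widetilde E$, the right sides are zero and $\theta=0$ near $\lambda_l$.

The Fourier transform of $\overline{g_1}$ is supported in $(-\infty,0)$. Therefore the real function $w_1=g_1+\overline{g_1}$ also satisfies (7) for every $l$.

*Step 4: localization in time.* We have $g_1=\kappa*g$, where $\widehat\kappa=\theta$ and
$$
|\kappa^{(n)}(t)|\le C_{n,q}(\Lambda')^{n+1}(1+\Lambda|t|)^{-q}. \tag{9}
$$
Put $w=\chi_1(t/\ell)w_1$. Let $\mathcal Ry$ be the extension of $w\nu$ that is constant along normals, multiplied by a fixed cutoff in a tubular neighbourhood of $\partial\Omega$. The first estimate of the lemma follows from (8) and (9).

By (4) and Step 3,
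$$
\langle L[\mathcal Ry]\phi_j-y_j,\varphi_l\rangle=i\iint f_j\,e^{i\lambda_lt}\,\partial_\nu\varphi_l,
$$
where
$$
f_j=w\,(\partial_\nu e^{-itA}\phi_j-m_j)-(1-\chi_1(t/\ell))\,w_1m_j .
$$
Every time derivative of $f_j$ is $O(\Lambda^{-\infty})\|y\|$ in $L^1(\mathbb R;L^2(\partial\Omega))$. For the first term this follows from (5), since $|t|\le2\ell$ on the support of $w$. The second term is supported at distance at least $c\ell$ in time from $\operatorname{supp}g$. For it the claim follows from (9), since $\Lambda\ell\geq\Lambda^{3/4}$.

Integrating by parts $n$ times in $t$, and using $\|\partial_\nu\varphi_l\|_{L^2(\partial\Omega)}\le C\lambda_l$, we bound the $l$-th coefficient by $\lambda_l^{1-n}O(\Lambda^{-\infty})\|y\|$. For a fixed large $n$ this is square summable in $l$, by Weyl's law. This proves the second estimate. ∎

## 6. Proof of Theorem B

Let $a$ be as in Lemma 6 and put $b=a+6$. Fix integers
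$$
\sigma\geq\max(4b+3,\ a+2k),\qquad s=3\sigma+4 .
$$
We prove the theorem with $s+1$ in place of $s$. The frames with $\|u\|_{s+1}\le R$ form a compact set $\mathcal U$ in $(X^s)^N$.

We work on the time interval $[-T/2,T/2]$. It suffices to steer every $u\in\mathcal U$, during $[-T/2,0]$, to one fixed *real* frame. Indeed, we can then apply this to $u^0$ and to $\overline{u^1}$, and reverse time in the second motion.

### 6.1. Scales

Let $\Lambda_0$ be large and put
$$
\Lambda_{n+1}=\Lambda_n^{3/2},\qquad \ell_n=\Lambda_n^{-\delta/2},\qquad r_n=\Lambda_n^{-\sigma}.
$$
The intervals $(-2\ell_n,-\ell_n)$ are disjoint, lie in $(-1,0)$, and follow one another towards $0$. Let $P_n$ be the spectral projector of $A$ on $[0,\Lambda_n]$, and put $Q_n=1-P_n$ and $\Pi_n=P_{n+1}-P_n$. Let $\mathcal R_n$ be given by Lemma 6 with $\Lambda=\Lambda_n$.

For a tuple $y$ in the range of $\Pi_n$ with $\|y\|\le2r_n$, and any tuple $e$, define
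$$
V_n(y)=V[\mathcal R_ny],\qquad \mathcal N_n(e,y)=V_n(y)(\phi+e)-\phi-e-y .
$$
For every $q\geq1$, the following estimates hold with constants independent of $n$ and $\Lambda_0$:
$$
|\mathcal R_ny|_k\le C\Lambda_n^{-2}, \tag{10}
$$
$$
\|\mathcal N_n(e,y)\|\le C\Lambda_n^b\|y\|\|e\|_1+C\Lambda_n^{2b}\|y\|^2+C_q\Lambda_n^{-q}\|y\|, \tag{11}
$$
$$
\|V_n(y)v\|_q\le C_q\big(\|v\|_q+\Lambda_{n+1}^q\|v\|\big). \tag{12}
$$
Estimate (10) follows from Lemma 6, and (11) from Lemmas 2 and 6. For (12), note that for $l\geq1$,
$$
|\mathcal R_ny|_{l+3}\le C_l\Lambda_n^{b-\sigma}\Lambda_{n+1}^{l-1}\le C_l\Lambda_{n+1}^{l-1}.
$$
The chain rule then gives $\|\partial_t^lH\|\le C_l\Lambda_{n+1}^{l-1}$. Also $\|H-A\|\le\frac12$, by (10). So Lemma 1 applies with $\Lambda=\Lambda_{n+1}$.

We fix $\Lambda_0$ so large that the right side of (10) is at most $\varepsilon$ and the inequalities of §§6.2–6.3 hold. This choice does not depend on $u$ or $T$.

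### 6.2. The initial motion

Let $p$ range over the tuples in the range of $P_0$ with $\|p\|\le2r_0$. The tuple $\phi+p$ is linearly independent, so it has a unique polar decomposition
$$
\phi+p=\psi(p)S(p),
$$
with $\psi(p)$ a frame and $S(p)$ a positive definite $N\times N$ matrix. Both are continuous in $p$. The frame $\psi(0)$ is real, and it will be our target.

Apply Proposition 5 on $[-T/2,-1]$, with targets $e^{iA}\psi(p)$ and a small $\eta$. For all large $T$, uniformly in $u\in\mathcal U$, we get smooth $\Gamma$-loops $h^p$ with $|h^p-\mathrm{id}|_k\le\varepsilon$ and
$$
e^{-iA}(U_{h^p}u)\,S(p)=\phi+p+\rho(p),\qquad\|\rho(p)\|\le r_0/4,\quad\|\rho(p)\|_s\le1. \tag{13}
$$
The map $\rho$ is continuous in $L^2$.

We look for $p$ and sequences $(e_n)$, $(y_n)$ such that
$$
e_0=p+\rho(p),\qquad e_{n+1}=e_n+y_n+\mathcal N_n(e_n,y_n),\qquad e_n\to0. \tag{14}
$$

### 6.3. The fixed point

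Let $\mathcal K$ be the set of all $(p,(e_n)_{n\ge0},(y_n)_{n\geq0})$ such that $p=P_0p$, $y_n=\Pi_ny_n$, and
$$
\|p\|\le2r_0,\qquad\|y_n\|\le2r_n,\qquad\|e_n\|\le r_n,\qquad\|e_n\|_s\le\Lambda_n^{s+1}.
$$
It is nonempty and convex, and it is compact for the product of the $L^2$ topologies.

Write $\mathcal N_n=\mathcal N_n(e_n,y_n)$. Define a continuous map on $\mathcal K$ by
$$
\begin{aligned}
p'&=P_0(e_0-\rho(p)),\\
y_n'&=\Pi_n(e_{n+1}-e_n-\mathcal N_n),\\
e_0'&=P_0(e_1-\mathcal N_0)+Q_0\rho(p),\\
e_n'&=P_n(e_{n+1}-\mathcal N_n)+Q_n(e_{n-1}+\mathcal N_{n-1})\qquad(n\geq1).
\end{aligned}\tag{15}
$$
Thus low frequencies are determined backward in time and high frequencies forward.

We check that this map preserves $\mathcal K$. On $\mathcal K$, the choice of $s$ gives
$$
\|Q_{n+1}e_n\|\le\Lambda_{n+1}^{-1}\|Q_{n+1}e_n\|_1\le\Lambda_{n+1}^{-s}\Lambda_n^{s+1}=\Lambda_n^{-1}r_{n+1}\le r_{n+1}/4 .
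$$
In particular $\|e_n\|_1\le2\Lambda_{n+1}r_n$. By (11) with $q=\sigma$, and since $\sigma\geq4b+3$,
$$
\|\mathcal N_n\|\le C\Lambda_n^{2b-2\sigma}\le C\Lambda_n^{-3/2}r_{n+1}\le r_{n+1}/4 .
$$
Hence
$$\|p'\|\le2r_0,\qquad \|y_n'\|\le2r_n,\qquad\|e_n'\|\le2r_{n+1}+r_n/2\le r_n.$$

It remains to bound the high norms. We have $\|e_0'\|_s\le\Lambda_0^s+1$. For $n\geq1$, since $Q_ny_{n-1}=0$,
$$
Q_n(e_{n-1}+\mathcal N_{n-1})=Q_n\big(V_{n-1}(y_{n-1})(\phi+e_{n-1})-\phi\big).
$$
By (12),
$$
\|e'_n\|_s\le\Lambda_n^s+C\big(1+\Lambda_{n-1}^{s+1}+\Lambda_n^s\big)\le C'\Lambda_n^s\le\Lambda_n^{s+1}.
$$

By the Schauder–Tychonoff theorem, the map (15) has a fixed point in $\mathcal K$. This point solves (14). Indeed, (15) gives the $P_0$ and $Q_0$ components of the first equation in (14), and the $P_n$, $\Pi_n$ and $Q_{n+1}$ components of the second.

### 6.4. Exact arrival

Use the loop $h^p$ on $[-T/2,-1]$, and $\mathrm{id}+\sum_n\mathcal R_ny_n$ on $[-1,0]$. By (10) the series converges in $C^k$, and its terms have disjoint supports. So this is a $C^k$ $\Gamma$-loop within $\varepsilon$ of the identity.

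Let $v(t)$ be the solution with $v(-T/2)=u$. The second equation in (14) says that $\phi+e_{n+1}=V_n(y_n)(\phi+e_n)$. Right multiplication by a matrix commutes with the evolution. So (13) and (14) give
$$
e^{itA}v(t)\,S(p)=\phi+e_n\qquad\text{at }t=-2\ell_n .
$$
Since $v$ is continuous in $L^2$, letting $n\to\infty$ gives $v(0)S(p)=\phi$. Now $v(0)$ is a frame and $S(p)$ is positive definite. By uniqueness of the polar decomposition, $v(0)=\psi(0)$, as required.

### 6.5. Smoothness

Assume that $u$ lies in $X^\infty$. We show that the loop just constructed is $C^\infty$. Constants may now depend on $u$, $T$ and $\Lambda_0$.

By (13) and Lemma 1, $e_0$ lies in $X^\infty$. For any $q\ge1$, put $x_n=\Lambda_n^{-q}\|\phi+e_n\|_q$. By (12),
$$x_{n+1}\le C_q(\Lambda_n^{-q/2}x_n+1),$$
so $(x_n)$ is bounded. Therefore $\|Q_{n+1}e_n\|_1\le C\Lambda_{n+1}^{1-q}\Lambda_n^q$ for every $q$. That is,
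$$
\|Q_{n+1}e_n\|_1=O(\Lambda_n^{-\infty}). \tag{16}
$$

Suppose that $\|e_n\|+\|y_n\|=O(\Lambda_n^{-\mu})$ for some $\mu\geq\sigma$. This is true for $\mu=\sigma$. By (11) and (16), $\|\mathcal N_n\|=O(\Lambda_n^{2b-2\mu})$. The last line of (15) then gives
$$
\|e_n\|=O\Big(\Lambda_n^{-\frac32\mu}+\Lambda_n^{-\frac23(2\mu-2b)}\Big)=O(\Lambda_n^{-\mu-1}),
$$
because $\mu\geq4b+3$. The second line of (15) gives the same bound for $y_n$.

By induction on $\mu$, $\|y_n\|=O(\Lambda_n^{-\infty})$. By Lemma 6, the series $\sum\mathcal R_ny_n$ converges in every $C^q$. This completes the proof of Theorem B. ∎

## 7. Condition (H) and the proof of Theorem A

### 7.1. Checking (H)

Let $z\in E([\lambda-\lambda^{1/4},\lambda+\lambda^{1/4}])$ with $\lambda$ large. Then $\|(A-\lambda)z\|\le\lambda^{1/4}\|z\|$ and $\|\nabla z\|\geq\frac12\lambda^{1/2}\|z\|$. Rellich's identity reads
$$
2\|\nabla z\|^2=\int_{\partial\Omega}(x\cdot\nu)|\partial_\nu z|^2+2\operatorname{Re}\big\langle(A-\lambda)z,\ x\cdot\nabla z+\tfrac d2z\big\rangle .
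$$
The last term is $O(\lambda^{-1/4})\|\nabla z\|^2$. So (H) holds for $\Gamma=\Gamma_0=\partial\Omega$.

Suppose next that the wave equation is observable from a compact set $\Gamma_0\subset\Gamma$. This means that, for some $T_1$, the energy of every Dirichlet wave $W$ is at most $C\|\partial_\nu W\|^2_{L^2((0,T_1)\times\Gamma_0)}$.

Take $W=e^{it\sqrt A}z$. The difference $W-e^{it\sqrt\lambda}z$ solves a wave equation with zero initial position, and with source and initial velocity of size $O(\lambda^{1/4}\|z\|)$ in $L^2$. By hidden regularity [15], its normal derivative has the same size in $L^2((0,T_1)\times\partial\Omega)$. Hence
$$\|\nabla z\|\le C\|\partial_\nu z\|_{L^2(\Gamma_0)}+C\lambda^{1/4}\|z\|,$$
and (H) follows.

### 7.2. Proof of Theorem A

We use the classical lens transformation, as in [4, 11, 19]. Let $f(t)>0$ be smooth, let $d\tau/dt=f^{-2}$, and put
$$
\Omega(t)=f(t)\,\widetilde\Omega(\tau),\qquad u(t,x)=f^{-d/2}\exp\Big(\frac{if'|x|^2}{4f}\Big)\,v\Big(\tau,\frac xf\Big).
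$$
A direct computation shows that (1) is equivalent to
$$
i\partial_\tau v=-\Delta v+\mathsf q(\tau)|y|^2v\quad\text{for }y\in\widetilde\Omega(\tau),\qquad \mathsf q=\tfrac14f^3f'', \tag{17}
$$
with Dirichlet conditions.

Work on $[-T/2,T/2]$. Fix a smooth positive function $F$ with $F(r)=|r|$ for $|r|\geq\frac12$. For $0<\epsilon<T/4$ put
$$
f(t)=\epsilon F(t/\epsilon)\qquad\text{for }|t|\le T/4.
$$
Extend $f$ to a smooth positive function on $\mathbb R$, independently of $\epsilon$, with $f=1$ on a neighbourhood of $\{|t|\ge T/2\}$. Then $u=v$ at $t=\pm T/2$.

On $I_\epsilon=[-T/4,-\epsilon]$ we have $f=|t|$ and $\mathsf q=0$. So there (17) is equation (1) in the time $\tau$. The $\tau$-length of $I_\epsilon$ is $1/\epsilon-4/T$, which tends to infinity as $\epsilon\to0$.

Outside $I_\epsilon$ take $\widetilde\Omega=\Omega$. On the remaining intervals, the propagators of (17) and their inverses are bounded on every $X^s$, uniformly in $\epsilon$:

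- On $[-T/2,-T/4]$ and $[T/4,T/2]$ they do not depend on $\epsilon$, and Lemma 1 applies.
- On $[\epsilon,T/4]$ the evolution is free.
- On $[-\epsilon,\epsilon]$ put $r=t/\epsilon$. Then $\mathsf q=\frac{\epsilon^2}4(F^3F'')(r)$ and $dr/d\tau=\epsilon F(r)^2$. So $\partial_\tau^l\mathsf q=O(\epsilon^{2+l})$ on a $\tau$-interval of length $O(1/\epsilon)$, and $\mathsf q$ vanishes near its ends. Lemma 1 applies with $\Lambda=1$ and $C_0$ independent of $\epsilon$.

Let $s$ be given by Theorem B for $\Gamma=\partial\Omega$, taking $k=4$ in the smooth case. Propagate $u^0$ forward to the left end of $I_\epsilon$, and $u^1$ backward to its right end. This gives two frames bounded in $X^s$ by some $R$ independent of $\epsilon$. They lie in $X^\infty$ if $u^0$ and $u^1$ do.

For small $\epsilon$, the $\tau$-length of $I_\epsilon$ exceeds the time $T_0$ of Theorem B. That theorem then gives a loop $\widetilde h$, supported in this $\tau$-interval, that joins the two frames. The loop $h_t=f(t)\,\widetilde h_{\tau(t)}$ has the required regularity and steers $u^0$ to $u^1$. ∎

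## 8. Two obstructions

Let $z$ be a time-independent function that belongs to $H^2\cap H_0^1(\Omega(t))$ for all $t$ and vanishes near the moving part of the boundary. Let $u$ be a solution of (1) of norm one. Then $i\frac d{dt}\langle u,z\rangle=\langle u,-\Delta z\rangle$. So for every real $\mu$,
$$
|\langle u(T),z\rangle-e^{-i\mu T}\langle u(0),z\rangle|\le T\|(\Delta+\mu)z\|. \tag{18}
$$

**Fast control needs large deformations.** Suppose that a fixed ball stays inside $\Omega(t)$ for all $t$. Let $z$ be smooth, of norm one, and compactly supported in this ball. By (18) with $\mu=0$, steering $z$ to $-z$ takes time at least $2/\|\Delta z\|$. Hence $T_0$ in Theorem B cannot be arbitrarily small when $\varepsilon$ is small.

**Theorem B needs a condition on $\Gamma$.** Let $\Omega=\{1<|x|<3\}\subset\mathbb R^2$ and let $\Gamma$ be the inner circle. Consider $\Gamma$-loops for which the inner boundary stays in $\{|x|<2\}$.

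Let $j_n$ be the first positive zero of the Bessel function $J_n$. The whispering gallery modes $J_n(j_n|x|/3)e^{in\vartheta}$ of the disc have eigenvalues $\mu_n=j_n^2/9\sim n^2/9$. After normalization, they are $O(e^{-cn})$ in $H^1(\{|x|<5/2\})$. Multiply them by a smooth radial cutoff that equals $0$ for $|x|\le2$ and $1$ for $|x|\geq5/2$, and normalize again. This gives orthonormal functions $z_n\in X^\infty$, $n\geq 1$, with
$$
\|z_n\|_s=O(n^{2s}),\qquad\|(\Delta+\mu_n)z_n\|=O(e^{-cn}).
$$
They are orthogonal to the ground state of $\Omega$, which is radial. By (18), every state $u$ reachable from the ground state by such a loop satisfies $\langle u,z_n\rangle=O(e^{-cn})$. The normalization of $\sum_ne^{-\sqrt n}z_n$ is a smooth state that violates this bound. So no such loop reaches it, in any time, although by Proposition 5 it can be approximated in every $X^s$.
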